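# Complements and the Price of Credibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller who talks to bidders in private can break her own rules whenever no single bidder would notice. We ask when she can still earn the full-commitment profit. Bidders have independent one-dimensional values and never pay more than their value for what they receive. We show that a credible optimal auction exists for all priors if and only if the bidders are substitutes for the seller. Under a feasibility constraint, this means that the feasible sets form a matroid. We also show that the loss from credibility is unbounded. With a large fixed cost, every credible auction in which bidders use pure strategies earns a fraction of the optimal profit that is exponentially small in the number of bidders. Both negative results cover every finite extensive form, strategy-proof or not.

## 1 Introduction

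We study which markets admit an auction that is both credible and optimal, and show that the answer depends on whether the bidders are substitutes for the seller. If they are, an ascending auction earns the full-commitment profit and gives her no reason to cheat. If they are not, there are priors under which every credible auction falls short, however many rounds it has. The shortfall can exceed any constant factor.

Complementarities among buyers are common. Two regional bidders for spectrum may together displace a national one. A product may be worth making only if enough customers order it. Often the seller deals with each buyer separately, and no buyer can check what the others were told.

We use the definition of Akbarpour and Li (2020). An auction is *credible* if the seller cannot gain from a deviation that leaves each bidder with an observation he could have had under the rules. They show that credibility costs nothing for a single good, and more generally under a matroid constraint. Outside matroids, it has remained open whether some credible auction is optimal, or even approximately optimal. The negative results we know of concern particular classes of auctions, such as static or strategy-proof ones. The general question is harder because the seller's incentives depend on what she learns and when, so direct mechanisms are not enough.

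Our first result is that any complementarity creates a loss (Theorem 1). An example shows the temptation that the seller faces.

**Example 1.** There are two goods. Bidders 1 and 2 want one each, and their values are 6 or 8 with equal probabilities. Bidder 3 wants both and has a known value of 9. The low value has virtual value 4, so the optimal auction serves bidders 1 and 2 unless both are low.

Here is one implementation. Bidder 1 bids 7 if high and 6 if low. After a bid of 7, bidder 2 is offered the price 6. After a bid of 6, he is offered the price 8, and if he refuses, bidder 3 buys both goods for 9.

Suppose that bidder 1 bids 6. The rules give the seller $\frac12\cdot14+\frac12\cdot9=11.5$. She can instead treat bidder 2 as if the bid had been 7, and treat bidder 1 as if bidder 2 had accepted the price 8. This gives her 12, and nobody sees anything unusual. ∎

The example does not settle the matter. The seller is tempted because she learns too much about one bidder while knowing too little about the other. A longer auction could release information in small steps, alternate between the bidders, and have them randomize. We show that no such scheme works. The seller's beliefs about the two bidders move one at a time, and a bi-convex function of these beliefs forces them, with probability bounded away from zero, into a region where she wants to cheat.

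Our main result is that the loss is unbounded (Theorem 2). Suppose that a good costs a fixed amount to produce and can then be supplied to any subset of $n$ buyers. If the cost per buyer is below the monopoly revenue per buyer, a posted price is credible and asymptotically optimal. If it is above, then for a broad class of priors every credible auction with pure bidder strategies earns at most $e^{-\gamma n}$ times the optimal profit, for some $\gamma>0$.

The proof uses a deviation that works against any extensive form. The seller tells each bidder a separate story, drawn from the law of his own conversation conditional on production. She pauses each story just before it would commit her, and produces only if the payments in prospect cover the cost. An information inequality shows that the separate stories reach favorable outcomes at least as easily as the real auction does. She can then select on actual payments, whereas optimality requires selecting on virtual values.

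Finally, an ascending auction is credible and optimal under substitutes (Theorem 3). This step adapts known arguments and completes the characterization.

The results carry two lessons. First, the success of credible ascending auctions is a property of substitutes: with complements, giving up strategy-proofness and adding rounds does not restore it. Second, an intermediary that enforces a production threshold, as crowdfunding platforms do, provides commitment that private communication need not be able to replace.

### 1.1 Related Literature

The closest work is Akbarpour and Li (2020), whose supplement treats matroid constraints and a simple public-good setting. Ganesh and Zhang (2025) extend the cryptographic deferred-revelation auction of Ferreira and Weinberg (2020) to matroids. They show that this particular auction is not credible under any other downward-closed constraint. Lovén et al. (2026) prove an impossibility for static strategy-proof mechanisms on polymatroids. Daskalakis et al. (2020) obtain a credible constant-factor approximation for additive bidders, using entry fees and all-pay auctions. Their losers pay, which we rule out.

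The deviation in Theorem 1 uses an early reply to choose what a later bidder is told. Banchio, Skrzypacz and Yang (2025) use deviations of this kind to show that a seller with a private cost has no credible optimal static auction for one good. Our seller starts with no private information, and our results include dynamic auctions. Nakamura and Okamoto (2026) let the seller simulate a bidder's answers in order to show that protecting losers' privacy conflicts with credibility. Dequiedt and Martimort (2015) study a related form of opportunism in direct mechanisms.

Cornelli (1996) derives the optimal mechanism with a fixed cost under commitment. Ellman and Hurkens (2019) show that committing to a funding threshold raises profit in crowdfunding. We bound the profit of every credible protocol in this environment.

We borrow several tools. The substitutes condition and the adjustment process in Theorem 3 come from Kelso and Crawford (1982); see also Bikhchandani et al. (2011) and Milgrom and Segal (2020). Bi-convex functions of beliefs come from Aumann and Hart (1986). Lemma 3 adapts the superadditivity of relative entropy, as used by Csiszár (1984) for conditional limit theorems and by Bar-Yossef et al. (2004) for communication protocols.

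Section 2 sets up the model. Sections 3 and 4 prove the two negative results, and Section 5 proves the positive one. Section 6 discusses their limits, and Section 7 concludes.

## 2 Model

A seller faces bidders $N=\{1,\dots,n\}$. Bidder $i$ has value $\theta_i\ge0$ for being served. Values are independent, and each prior has finite support. Serving $S\subseteq N$ costs $c(S)\in[0,\infty]$, where $c$ is nondecreasing and $c(\emptyset)=0$. The set $S$ is **feasible** if $c(S)<\infty$. An outcome is a feasible set $S$ together with payments $t_i$. Bidder $i$ gets $\theta_i\mathbf 1_{i\in S}-t_i$, and the seller gets $\sum_i t_i-c(S)$.

At each move, the seller either sends a private message to one bidder, who then replies, or ends the game by choosing an outcome. The **transcript** lists all moves so far. A bidder's **history** lists his own messages and replies. His **observation** is his final history, together with whether he is served and what he pays.

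A **protocol** consists of a strategy for the seller and a strategy for each bidder. Strategies may randomize, with finite support. The number of moves is bounded, but the bound may depend on the protocol. A protocol is **pure** if the bidders do not randomize; the seller still may. An event is **on path** if it has positive probability under the protocol.

We consider only protocols that are Bayesian incentive compatible for the bidders and that satisfy, on path,
$$0\le t_i\le\theta_i\mathbf 1_{i\in S}.$$
We call the latter condition **ex post participation**.

Fix the bidders' strategies. Another strategy for the seller is **safe** if it always serves a feasible set and always gives each bidder an on-path observation. The protocol is **credible** if no safe strategy has a higher expected profit.

Our benchmark $\Pi^*$ is the highest expected profit under full commitment, subject to Bayesian incentive compatibility and interim participation. A protocol is **optimal** if it earns $\Pi^*$.

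We use the following facts from Myerson (1981), in their finite-support form (Elkind 2007). Let a bidder have values $v_1<\dots<v_K$ with probabilities $f_k$. His virtual values are
$$\varphi_k=v_k-(v_{k+1}-v_k)\frac{f_{k+1}+\dots+f_K}{f_k},\qquad \varphi_K=v_K .$$
Let $x_k$ and $T_k$ be his interim service probability and payment, and let $U_1\ge0$ be the interim payoff of his lowest type. The downward incentive constraints and summation by parts give
$$T_k\le \hat T_k-U_1,\qquad \sum_k f_k\hat T_k=\sum_k f_k\varphi_kx_k,\qquad\text{where }\ \hat T_k:=v_kx_k-\sum_{j<k}(v_{j+1}-v_j)x_j. \tag{1}$$
Moreover,
$$\Pi^*=\mathbb E\max_S\Big\{\sum_{i\in S}\bar\varphi_i(\theta_i)-c(S)\Big\}. \tag{2}$$
Here $\bar\varphi_i$ is the ironed virtual value. The support splits into consecutive intervals, $\bar\varphi_i$ is the average of $\varphi_i$ on each, and these averages are strictly increasing. If $\varphi_i$ is strictly increasing, then $\bar\varphi_i=\varphi_i$. Threshold payments attain $\Pi^*$, so ex post participation by itself costs nothing.

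For $p\in(0,\infty)^N$, let $X(p)$ be the maximizer of $\sum_{i\in S}p_i-c(S)$ whenever it is unique. The cost function satisfies **substitutes** if raising other bidders' prices never brings back a rejected bidder. That is, if $p\le p'$, $p_i=p_i'$, both maximizers are unique and $i\notin X(p)$, then $i\notin X(p')$.

### 2.1 Role of the Assumptions

**Ex post participation.** Without some restriction on payments, credibility is free. The seller can ask for values and charge $\bar\varphi_i(\theta_i)$ for service. She adds a fee or rebate that does not depend on service, chosen to match the optimal interim payment. Her profit is then virtual surplus plus a constant, so she wants to follow the optimal rule. For a similar reason, Akbarpour and Li focus on auctions in which only winners pay. Our condition adds that a winner pays at most his value, as he does in the standard first-price, descending and ascending auctions.

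**Randomization.** The standard model of credibility has pure bidder strategies, and ours is more permissive. Our negative results use only that no type gains by copying another type's strategy. They therefore also apply when some replies are drawn by a trusted random device that the seller and the bidder concerned both observe.

### 2.2 Plans

A safe deviation can be assembled one bidder at a time. Fix a protocol and an on-path history $h$ of bidder $i$. A **plan** at $h$ is a possibly random rule for completing the conversation with $i$ and choosing his service and payment, such that his observation is always on path.

Let $r_i(h)$ be the smallest probability, over plans at $h$, that $i$ is served. The minimum exists because there are finitely many deterministic plans. Bidder $i$ is **free** at $h$ if $r_i(h)=0$, and **bound** otherwise. A plan that surely leaves him unserved **releases** him.

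**Lemma 1.** *Let $y$ be an on-path transcript, with histories $(h_i)_{i\in N}$.*

1. *Conditional on $y$, the values are independent, and the law of $\theta_i$ depends only on $h_i$. The same posteriors apply under any safe deviation.*
2. *Let $E$ be an event about $\theta_{-i}$ with $\mathbb P(E\mid y)>0$. Some plan at $h_i$ gives $i$'s value, service and payment the joint law that they have under the protocol conditional on $y$ and $E$.*
3. *If no reply is pending at $y$, the set of bound bidders is feasible.*

The proof is in Appendix A.1. For part 2, the seller plays the other bidders' roles herself.

Starting from any on-path transcript, the seller may run plans in any order, choose later plans in light of earlier results, and announce the outcome at the end. This is safe as long as the served set is feasible. In a credible protocol it cannot raise her conditional expected profit, since she could deviate at that transcript alone.

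## 3 Non-Credibility under Complements

Our first result shows that the problem in Example 1 arises under every failure of substitutes and in every extensive form.

**Theorem 1.** *Suppose that $c$ does not satisfy substitutes. Then there are priors and $\varepsilon>0$ such that every credible protocol earns at most $\Pi^*-\varepsilon$. Two bidders have two possible values each, and all other values are known.*

The constant $\varepsilon$ does not depend on the protocol, so the loss does not vanish as the number of rounds grows.

*Proof.* **Step 1. Two complementary bidders.** Let substitutes fail at $p\le p'$ for bidder $i$. Add the same small generic vector to $p$ and $p'$. We may then assume that distinct feasible sets have distinct profits at every vector whose coordinates are taken from $p$ or $p'$.

Move from $p$ to $p'$ one coordinate at a time. At some step, raising the price of a bidder $j\ne i$ brings $i$ into the maximizer. At that step, let $A$ be the best set without $j$ and $B$ the best set with $j$. Neither depends on $j$'s price. So the maximizer changes from $A$ to $B$, we have $i,j\in B\setminus A$, and the two sets tie at an intermediate price.

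Rename $i,j$ as $1,2$, and let $p$ now denote the tying price vector. There are $\pi_0$ and $d>0$ such that, at $p$, the sets $A$ and $B$ yield $\pi_0$ and every other set yields at most $\pi_0-2d$.

**Step 2. The priors.** Each bidder $k\notin\{1,2\}$ has the known value $L_k:=p_k$. For $k\in\{1,2\}$, let $L_k:=p_k+3d$, and put $L:=\max\{L_1,L_2\}$. Choose $q\in(0,\frac14]$, then $\Delta$, then $\eta\in(0,q)$ so that
$$\tfrac54q\,(6d+L)\le\tfrac d4,\qquad \Delta=4d\,\frac{1-q}{q},\qquad \eta\,(\Delta+6d+L)\le\tfrac d4 . \tag{3}$$
Bidder $k\in\{1,2\}$ is *high*, with value $L_k+\Delta$, with probability $q$. Otherwise he is *low*, with value $L_k$. His virtual values are $L_k+\Delta$ and $p_k-d$.

If both are low, the unique maximizer of virtual surplus is $A$. If exactly one is high, then relative to the prices $p$, the set $B$ gains $2d+\Delta$, the set $A$ gains nothing, and every other set gains at most $3d+\Delta$. So the unique maximizer is $B$. It is also $B$ if both are high. Denote the maximizer by $S^*(\theta)$.

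Fix a credible protocol with profit $\Pi$, and define its *defect*
$$D:=\mathbf 1_{S\ne S^*(\theta)}+\sum_{k\in N}\mathbf 1_{\theta_k=L_k}\big(L_k\mathbf 1_{k\in S}-t_k\big).$$
Ex post participation makes every term nonnegative. By (1) and (2), there is $a>0$, depending only on $c$ and the priors, such that
$$\Pi^*-\Pi\ge a\,\mathbb E D. \tag{4}$$
For a transcript $y$, let $m(y):=\mathbb E[D\mid y]$. Let $q_1(y)$ and $q_2(y)$ be the posterior probabilities that bidders 1 and 2 are high, and put $q_k:=0$ for the others. Below, $C$ denotes positive constants that depend only on $c$ and the priors.

**Step 3. The deviation.** Consider an on-path transcript $y^-$ with $q_1,q_2\ge\eta$. Suppose that a reply by bidder 1 leads to an on-path transcript $y$ with $q_1<\eta$ and $q_2<\frac54q$. Put
$$\delta:=\max\{m(y^-),m(y)\}/\eta .$$
We show that $\delta$ is bounded away from zero. From here on, $q_1$ and $q_2$ are evaluated at $y$.

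By Lemma 1(2), there are plans $\sigma_k$ that simulate the protocol as follows:

- for bidder 1, conditional on $y$ and on bidder 2 being high;
- for each $k\ne1$, conditional on $y^-$ and on bidder 1 being high.

A bidder $k\neq1$ has the same history at $y^-$ and $y$, so all these plans are available at $y$. Each conditions on an event of probability at least $\eta$. Hence each simulation has expected defect at most $\delta$, and in each of them $S^*=B$.

For $k\notin B$, it follows that $r_k(h_k)\le\delta$. For $k\in B$, in the simulation we have
$$t_k\ge L_k\mathbf 1_{\theta_k=L_k}-(L_k+1)D,$$
so $\sigma_k$ collects at least $L_k(1-q_k)-C\delta$ in expectation.

At $y$, let the seller first run a service-minimizing plan with each $k\notin B$. If none of them is served, which has probability at least $1-n\delta$, she runs $\sigma_k$ with each $k\in B$. The served set is then a subset of $B$. Otherwise she runs service-minimizing plans with the members of $B$ as well. Then only bidders who were bound at $y$ are served, which is feasible by Lemma 1(3).

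The deviation is therefore safe. Since $\sum_{k\in B}L_k-c(B)=\pi_0+6d$, it earns at least
$$\pi_0+6d-L(q_1+q_2)-C\delta .$$

Under the protocol, profit is at most $\sum_{k\in S}\theta_k-c(S)$. This is at most $\pi_0$ if both bidders are low and $S=A$. It is always at most $\pi_0+6d$, plus $\Delta$ for each high bidder. So following the protocol from $y$ earns at most
$$\pi_0+(6d+\Delta)(q_1+q_2)+6d\,m(y).$$
Credibility now gives
$$6d\le(\Delta+6d+L)(q_1+q_2)+C\delta\le\tfrac{11}{2}d+C\delta,$$
where the second inequality uses (3), $q_1<\eta$ and $q_2<\frac54q$. Thus $\max\{m(y^-),m(y)\}\ge\alpha$ for a constant $\alpha\in(0,\eta]$ that does not depend on the protocol. The same holds with bidders 1 and 2 interchanged.

**Step 4. Such transcripts cannot be avoided.** Let
$$\Phi:=\big(\tfrac54q-q_1\big)^+\big(\tfrac54q-q_2\big)^+ .$$
The posteriors are martingales, and by Lemma 1(1) each move changes at most one of them. Since $\Phi$ is convex in each argument separately, it is a submartingale.

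Stop when $\min\{q_1,q_2\}$ first falls below $\eta$, or at the end of the game if it never does. The process $\Phi$ starts at $q^2/16$ and never exceeds $25q^2/16$. So with probability at least $1/25$, both posteriors are below $\frac54q$ when we stop. On this event there are two cases.

- One posterior has just fallen below $\eta$. By Step 3, $m$ has reached $\alpha$.
- The game has ended with both posteriors in $[\eta,\frac54q)$. Conditional on the transcript, each of the events $S^*=A$ and $S^*=B$ has probability at least $\eta$. The served set is wrong on one of them, so $m\ge\eta\ge\alpha$.

The process $m$ is a nonnegative martingale, so Doob's maximal inequality gives $\mathbb ED\ge\alpha/25$. By (4), the theorem holds with $\varepsilon=a\alpha/25$. ∎

## 4 The Exponential Loss Theorem

We now show that credible auctions cannot guarantee any fixed fraction of the optimal profit.

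Let the $n$ values be i.i.d. on $v_1<\dots<v_K$ with probabilities $f_k$, and let $c(S)=n\kappa$ for every nonempty $S$. We assume that the virtual values are strictly increasing and nonzero, and that
$$\varphi_1<0<\varphi_{K-1}.$$
Thus the optimal mechanism excludes some type and discriminates among the others. Put $\psi:=\max\{\varphi,0\}$ and $\mu:=\mathbb E\psi$. The number $\mu$ is the monopoly revenue from one buyer. By (2),
$$\Pi_n^*=\mathbb E\Big(\sum_i\psi(\theta_i)-n\kappa\Big)^+ .$$

If $\kappa<\mu$, credibility costs little. The seller can offer everyone the monopoly price and produce if the acceptances cover the cost. This is credible and earns at least $n(\mu-\kappa)=(1-o(1))\Pi_n^*$. Above $\mu$, the situation changes.

Define the **resolution** $\rho$ of a protocol as the smallest positive value of $r_i(h)$ over all bidders and on-path histories, with $\rho=1$ if there is none. In a pure protocol, a deterministic plan serves a set of types, so $\rho\ge\min_kf_k$.

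**Theorem 2.** *Let $\mu<\kappa<v_K$. There is $\gamma>0$ such that, for all large $n$, every credible pure protocol earns at most $e^{-\gamma n}\Pi_n^*$. The same bound holds for every credible protocol with $\rho\ge e^{-\gamma n}$.*

The following example conveys the idea.

**Example 2.** Values are uniform on $\{1,2,3\}$, so $\psi=(0,1,3)$. Let $\kappa=26/11\approx2.36$. When the optimal mechanism produces, the three types appear in proportions close to $1:2:8$. This happens with probability about $e^{-0.339n}$. Incentive compatibility makes their average payments, conditional on production, close to $0$, $2$ and $2.75$.

At these payments, the proportions $1:6:13$ bring in about $2.39$ per head and also cover the cost. They occur with the much larger probability $e^{-0.308n}$, up to subexponential factors. A committed seller does not produce there, because virtual surplus is only $2.25$ per head. An uncommitted seller would like to. ∎

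The example assumes that the seller can learn all the types and still decide whether to produce. A dynamic protocol might stop as soon as the virtual values look poor, or make payments depend on what she reports about the other bidders. We must show that she can get around any such design. Section 4.1 identifies the cheaper proportions in general, Section 4.2 constructs the deviation, and Section 4.3 completes the proof.

### 4.1 Payments and Virtual Values

Choose $\lambda>0$ so that $w:=e^{\lambda\psi}/\mathbb Ee^{\lambda\psi}$ satisfies $\mathbb E[w\psi]=\kappa$. This is possible because $\mu<\kappa<v_K$. Put
$$I:=\mathbb E[w\log w]=\lambda\kappa-\log\mathbb Ee^{\lambda\psi}>0 .$$
By Cramér's theorem (Dembo and Zeitouni 1998, Theorem 2.2.3), the probability that $\sum_i\psi(\theta_i)\ge n\kappa$ is $e^{-nI+o(n)}$, and so is the probability that the sum is at least $n\kappa+1$. Hence
$$\Pi_n^*=e^{-nI+o(n)}. \tag{5}$$

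Let $k_0$ be the first index with $\varphi_{k_0}>0$. Define $b_k:=0$ for $k<k_0$, and
$$b_k:=v_k-\sum_{k_0\le j<k}(v_{j+1}-v_j)\frac{w_j}{w_k}\qquad\text{for }k\ge k_0 .$$
These will be the average payments conditional on production.

**Lemma 2.** *There is a positive function $w'$ of $\psi$ such that $\mathbb Ew'=1$, $\mathbb E[w'b]>\kappa$ and $I':=\mathbb E[w'\log w']<I$.*

*Proof.* The identity in (1), applied to $x_k=w_k\mathbf 1_{k\ge k_0}$, gives $\mathbb E[wb]=\mathbb E[w\psi]=\kappa$.

The functions $1,\psi,b$ are all functions of $\psi$. We claim that they are linearly independent. Since $\psi$ is not constant, a dependence would have the form $b=\alpha_0+\alpha_1\psi$. The lowest type gives $\alpha_0=0$, and the equal means under $w$ give $\alpha_1=1$. But $b_{k_0}=v_{k_0}>\varphi_{k_0}$, because $k_0<K$.

Hence some linear combination $u$ of the three satisfies $\mathbb Eu=0$, $\mathbb E[u\psi]=-1$ and $\mathbb E[ub]=1$. Let $w'=w+su$. Then $\mathbb E[w'b]=\kappa+s$, and the derivative of $\mathbb E[w'\log w']$ at $s=0$ is $\lambda\mathbb E[u\psi]<0$. Any small $s>0$ works. ∎

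### 4.2 Separate Stories

Fix a protocol. Let $G$ be the event that the good is produced, meaning $S\ne\emptyset$, and suppose that $\mathbb P(G)>0$. Write $Q:=\mathbb P(\cdot\mid G)$.

Let $\tau$ be the first move by the seller after which either some bidder is bound or the game is over. Insert a *marker* into every bidder's observation just before this move. The marker is a bookkeeping device and is never sent. Let $Z_i$ be bidder $i$'s marked observation and $Y_i$ its initial part up to and including the marker. Let $Q_i$ be the law of $(\theta_i,Z_i)$ under $Q$.

The **story plan** for bidder $i$ builds $Z_i$ one symbol at a time. Replies come from the real bidder. Every other symbol, whether a message, the marker or the outcome, is drawn from its conditional law under $Q_i$ given the symbols so far. If a reply leads to a sequence of $Q_i$-probability zero, the seller inserts the marker if it is missing and finishes with any plan. All of these moves are on path.

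Let $R_i$ be the law of $(\theta_i,Z_i)$ under the story plan. Under $R_i$, the value $\theta_i$ has its prior law. Let $\ell_i:=Q_i(Y_i)/R_i(Y_i)$, which is a function of $Y_i$. We write $\mathrm{KL}$ for relative entropy, and $\ell_iR_i$ for the law with density $\ell_i$ with respect to $R_i$.

**Lemma 3.** *The story plans satisfy*
$$\sum_i\mathrm{KL}(Q_i\,\|\,R_i)\le\log\frac1{\mathbb P(G)},\qquad \sum_i\mathrm{KL}(Q_i\,\|\,\ell_iR_i)\le\log\frac1\rho .$$
*If all bidders are free at the start, then under $R_i$ bidder $i$ is free at his marker.*

The proof is in Appendix A.2. The first inequality says that making all the separate conversations resemble successful ones takes no more luck than the real auction needs to succeed. The second says that almost all of this luck is needed before the markers, while the seller can still withdraw.

### 4.3 Proof of Theorem 2

It suffices to prove the second statement. Suppose that it fails for every $\gamma>0$. By (5), along some sequence $n\to\infty$ there are credible protocols with $\rho\ge e^{-o(n)}$ and positive profit $\Pi\ge e^{-nI-o(n)}$.

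For quantities indexed by bidders, write $a_i\approx a_i'$ if $\frac1n\sum_i|a_i-a_i'|\to0$. Every on-path payment lies in $[0,v_K]$.

**Step 1. Conditional on production, only the values are tilted.** Payments are made only on $G$. Hence $\Pi\le nv_K\mathbb P(G)$, and positive profit implies $\sum_i\mathbb E_Qt_i>n\kappa$.

Let $x_{ik}$, $T_{ik}$ and $\hat T_{ik}$ be bidder $i$'s interim quantities from (1), each divided by $\mathbb P(G)$. Then
$$f_kx_{ik}=Q(\theta_i=v_k,\ i\in S),\qquad f_kT_{ik}=\mathbb E_Q[t_i\mathbf 1_{\theta_i=v_k}].$$
By (1), the slack $s_i:=\mathbb E_Q\psi(\theta_i)-\mathbb E_Qt_i$ is a sum of nonnegative terms:
$$s_i=\sum_{k\ge k_0}\varphi_k\,Q(\theta_i=v_k,\ i\notin S)+\sum_{k<k_0}|\varphi_k|f_kx_{ik}+\sum_kf_k(\hat T_{ik}-T_{ik}). \tag{6}$$

Let $wR_i$ be the law with density $w(\theta_i)$ with respect to $R_i$. Then
$$\mathrm{KL}(Q_i\|R_i)=\mathrm{KL}(Q_i\|wR_i)+I+\lambda\big(\mathbb E_Q\psi(\theta_i)-\kappa\big).$$
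Summing over bidders and applying Lemma 3 gives
$$\sum_i\mathrm{KL}(Q_i\|wR_i)+\lambda\sum_is_i+nI\le\log\frac1{\mathbb P(G)}\le nI+o(n). \tag{7}$$
Thus $s_i\approx0$. By Pinsker's inequality, also $\|Q_i-wR_i\|_1\approx0$.

Inequality (7) further gives $\mathbb P(G)\le e^{-nI}<\rho$ for large $n$. A bidder who was bound at the start would be served with probability at least $\rho$, by Lemma 1(2). So all bidders are free at the start.

**Step 2. The story plans collect $b$.** By Step 1, $Q(\theta_i=v_k)\approx f_kw_k$ and each term in (6) is $\approx0$. Hence
$$x_{ik}\approx w_k\mathbf 1_{k\ge k_0},\qquad T_{ik}\approx\hat T_{ik}\approx w_kb_k .$$
Since $Q_i$ is close to $wR_i$, we also have $f_kT_{ik}\approx w_k\,\mathbb E_{R_i}[t_i\mathbf 1_{\theta_i=v_k}]$. Therefore
$$\mathbb E_{R_i}[t_i\mathbf 1_{\theta_i=v_k}]\approx f_kb_k\qquad\text{for every }k. \tag{8}$$

**Step 3. The seller knows enough at the marker.** Lemma 3, Pinsker's inequality and $\log(1/\rho)=o(n)$ give $\|Q_i-\ell_iR_i\|_1\approx0$. With Step 1,
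$$\mathbb E_{R_i}\big|w(\theta_i)-\ell_i\big|=\|wR_i-\ell_iR_i\|_1\approx0 .$$
The function $w$ takes finitely many values, which do not depend on $n$. So rounding $\ell_i$ to the nearest of them recovers $w(\theta_i)$ with error probability $\approx0$. Since $w$ determines $\psi$, and hence $w'$, there is a bounded function $W_i$ of $Y_i$ such that $R_i\big(W_i\ne w'(\theta_i)\big)\approx0$.

Let $\beta_i:=\mathbb E_{R_i}[t_i\mid Y_i]$ be the payment in prospect at the marker. By (8),
$$\mathbb E_{R_i}[w'(\theta_i)\beta_i]\approx\mathbb E_{R_i}[W_i\beta_i]=\mathbb E_{R_i}[W_it_i]\approx\mathbb E_{R_i}[w'(\theta_i)t_i]\approx\mathbb E[w'b]. \tag{9}$$

**Step 4. The deviation.** The seller runs the story plans independently, each up to its marker. If $\sum_i\beta_i\ge n\kappa+1$, she completes them all. Otherwise she releases every bidder, which is possible by Lemma 3, and earns zero. This strategy is safe, and it earns at least the probability that $\sum_i\beta_i\ge n\kappa+1$ under $\bigotimes_iR_i$.

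Consider the tilted product law $\bigotimes_i(w'R_i)$. Under it, by (9), the sum $\sum_i\beta_i$ has mean $n\,\mathbb E[w'b]+o(n)$. The log-likelihood ratio $\sum_i\log w'(\theta_i)$ has mean $nI'$. Both sums have variance $O(n)$. By Lemma 2 and Chebyshev's inequality, for large $n$ the event
$$\sum_i\beta_i\ge n\kappa+1\quad\text{and}\quad\sum_i\log w'(\theta_i)\le nI'+n^{2/3}$$
has tilted probability at least $\frac12$. Its true probability is therefore at least $\frac12e^{-nI'-n^{2/3}}$.

Since $I'<I$, equation (5) shows that the deviation earns more than $\Pi_n^*\ge\Pi$ for large $n$. This contradicts credibility. ∎

## 5 Credibility under Substitutes

Under substitutes, the seller never regrets having turned a bidder away. She can therefore use an ascending auction, in which she learns that a value is low only by losing the bidder.

**Theorem 3.** *If $c$ satisfies substitutes, then for all priors there is a deterministic ascending auction that is credible and optimal.*

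*Proof.* For each bidder, number the intervals with positive ironed virtual value as levels $1,2,\dots$ in increasing order. The *price* of a level is the lowest value in its interval, and its *score* is its ironed virtual value. Level 0 has score 0.

Add a small generic positive constant to each bidder's scores. At every vector of levels, the maximizer $X$ for the perturbed scores is then unique, and it also maximizes the unperturbed objective.

First offer each bidder his level-1 price. If he accepts, he is active at level 1. If he refuses or has no such price, he is out at level 0. Then, while some active bidder lies outside the current $X$, offer one such bidder his next price. If he accepts, he moves up a level. If he refuses or has no next price, he is out at his current level. When all active bidders lie in $X$, serve them at their last accepted prices. Accepting exactly the prices at or below one's value is a dominant strategy, and ex post participation holds.

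*Optimality.* A bidder who went out at a positive level was outside $X$ at that time. Since then, only the other bidders' scores have risen. By substitutes he is still outside $X$ at the end. So the final $X$ consists of the set $W$ of active bidders and possibly some bidders at level 0. Since $c$ is nondecreasing, $W$ also maximizes the unperturbed objective.

The true scores $\max\{\bar\varphi_i(\theta_i),0\}$ equal the final scores outside $W$ and are weakly higher on $W$. Hence $W$ attains the maximum in (2). Service is constant on each ironed interval, and each winner pays the lowest value at which he would win. So the inequality in (1) is tight with $U_1=0$, and the profit is $\Pi^*$.

*Credibility.* This argument is due to Akbarpour and Li (2020). Under any safe deviation, each bidder still sees an increasing sequence of prices. He is served only if he has refused none, and then he pays the last one. His strategy therefore remains optimal and gives him a nonnegative payoff. The deviation is thus itself an incentive-compatible mechanism, and it earns at most $\Pi^*$. ∎

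Theorems 1 and 3 give the characterization.

**Corollary.** *A credible optimal protocol exists for all priors if and only if $c$ satisfies substitutes. If $c$ takes only the values $0$ and $\infty$, this holds if and only if the feasible sets are the independent sets of a matroid.*

Appendix A.3 proves the second sentence. In particular, credibility and optimality can already conflict with two goods and three single-minded bidders.

## 6 Discussion

### 6.1 Rare Commitments

Theorem 1 allows arbitrary mixing. Theorem 2 covers all pure protocols, and all mixed protocols in which the seller can always withdraw. It does not cover messages that bind her to serve a bidder with a positive but exponentially small probability.

Such messages may matter. When profit is itself exponentially small, a tiny risk of forced production can deter the seller from telling an optimistic story. We suspect that this device can recover the optimal exponent, but we have not proved it.

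### 6.2 Scope of the Negative Results

Theorem 1 concerns some priors for each cost function. It does not say that complements create a loss under every prior.

Theorem 2 holds for every prior in its class, and it is a statement about ratios. It applies to projects that are viable only when demand is unusually strong, so the optimal profit is also small.

Both proofs rely on bidders being unable to compare their observations. A verifiable public record of the bids and the outcome would expose the deviations, and would let the seller run the optimal direct mechanism.

## 7 Conclusion

With independent one-dimensional values and ex post participation, credibility is free for all priors exactly when bidders are substitutes for the seller. Any complementarity creates, for some priors, a loss that no number of rounds removes. With a fixed cost, credible pure protocols can lose all but an exponentially small fraction of the optimal profit. The corresponding questions for bidders with multidimensional values are not addressed here.

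## Appendix A: Omitted Proofs

### A.1 Proof of Lemma 1

*Part 1.* Under any strategy of the seller, the probability of $(\theta,y)$ has the form
$$\sigma(y)\prod_i f_i(\theta_i)\,s_i(h_i\mid\theta_i).$$
Here $\sigma(y)$ is the product of the probabilities of her moves, $f_i$ is bidder $i$'s prior, and $s_i(h_i\mid\theta_i)$ is the product of the probabilities of his replies. The claim follows.

In particular, the law of a reply depends only on the history of the bidder who gives it. So an on-path message is always followed by an on-path reply, even under a deviation.

*Part 2.* The seller draws $\theta_{-i}$ from its law given $y$ and $E$. She continues the protocol from $y$, generating the other bidders' replies herself and sending only the messages meant for $i$. By part 1, the resulting play has the law of the protocol given $y$ and $E$. Bidder $i$'s observation is therefore on path, and this is the required plan.

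*Part 3.* Continue the protocol from $y$. When a bound bidder receives a message, some reply of positive probability leaves him bound. Otherwise, sending that message and then releasing him would be a releasing plan. The other bidders' histories do not change in the meantime.

So with positive probability, all bidders who are bound at $y$ stay bound until the seller chooses the outcome. That outcome serves all of them, since an on-path outcome that leaves a bidder unserved is a releasing plan for him. The served set is feasible, and so are its subsets. ∎

### A.2 Proof of Lemma 3

Let $z$ be an initial part of $Z_i$ that ends with a message, and let $g(\cdot\mid z)$ be the law of bidder $i$'s reply to it. By Lemma 1(1), this is the law of the reply under $R_i$ given $z$. It is also its law under $\mathbb P$ given any transcript $y$ that induces $z$ and awaits this reply. Put
$$J_i(z):=Q(z)\,\mathrm{KL}\big(Q(\cdot\mid z)\,\|\,g(\cdot\mid z)\big),$$
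where $Q(z)$ is the $Q$-probability that $Z_i$ begins with $z$, and $Q(\cdot\mid z)$ is the $Q$-law of the next symbol.

The event $G$ is determined by the transcript. So by Lemma 1(1), the law of $\theta_i$ given $Z_i$ is the same under $Q_i$ and $R_i$. By construction, the two laws also agree on every symbol that is not a reply. The chain rule for relative entropy gives
$$\mathrm{KL}(Q_i\|R_i)=\sum_zJ_i(z),\qquad \mathrm{KL}(Q_i\|\ell_iR_i)=\sum_{z\text{ containing the marker}}J_i(z).$$

The law $Q(\cdot\mid z)$ is the average of $Q(\cdot\mid y)$ over the transcripts $y$ that induce $z$ and await the reply. By convexity of relative entropy,
$$J_i(z)\le\sum_{\text{such }y}Q(y)\,\mathrm{KL}\big(Q(\cdot\mid y)\,\|\,\mathbb P(\cdot\mid y)\big),$$
where the laws on the right are those of the next move.

A transcript awaits at most one reply, and it determines the marked history of the bidder concerned. So when we sum over $i$ and $z$, each $y$ appears at most once. Adding the nonnegative terms for the seller's moves and applying the chain rule again gives
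$$\sum_i\mathrm{KL}(Q_i\|R_i)\le\mathrm{KL}(Q\|\mathbb P)=\log\frac1{\mathbb P(G)} .$$

Let $y_\tau$ be the transcript through move $\tau$. The terms containing the marker involve only transcripts that extend or equal $y_\tau$. The same argument therefore gives
$$\sum_i\mathrm{KL}(Q_i\|\ell_iR_i)\le\mathbb E_Q\log\frac1{\mathbb P(G\mid y_\tau)} .$$
If the game ends at $\tau$, then $\mathbb P(G\mid y_\tau)=1$, $Q$-almost surely. Otherwise some bidder is bound at $y_\tau$. By Lemma 1(2), the protocol's continuation is a plan for him, so it serves him with probability at least $\rho$. In both cases $\mathbb P(G\mid y_\tau)\ge\rho$, which proves the second inequality.

Finally, suppose that all bidders are free at the start. Before the marker, the story plan sends only messages that, after the same history, are sent before $\tau$ with positive $Q$-probability. Bidder $i$ is free right after such a message, and hence after every possible reply to it. So he is free at his marker. ∎

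### A.3 Proof of the Corollary

It remains to compare substitutes with the matroid property when $c$ takes only the values $0$ and $\infty$.

In a matroid, the greedy algorithm shows that $i\notin X(p)$ if and only if $i$ is spanned by the bidders with strictly higher prices. This property persists when other prices rise, so substitutes holds.

Conversely, a downward-closed family that is not a matroid contains sets $F,F'$ with $|F\setminus F'|=1$ and $|F'\setminus F|=2$ such that no element of $F'\setminus F$ can be added to $F$ (Schrijver 2003, Theorem 39.1). Write $F'\setminus F=\{1,2\}$ and $F\setminus F'=\{3\}$.

Give the members of $F\cap F'$ very large prices, and give the bidders outside $F\cup F'$ very small generic prices. Let $p_3=3$ and $p_1=1$. At $p_2=1$, the maximizer contains bidder 3 and excludes bidder 1. At $p_2=4$, it contains bidders 1 and 2. So substitutes fails. ∎
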